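# Spiralling Multi-Peaked Blowup in the Two-Dimensional Nonlinear Schrödinger Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct exact multi-peaked collapsing solutions of the two-dimensional nonlinear Schrödinger equation with a power slightly above the cubic one. Chapman et al. recently described such states for peaks of equal phase, by formal asymptotics and numerics. We allow arbitrary phases and prove that nondegenerate equilibria of the associated particle system give finite-energy blowup solutions. The force balance and the exponentially small normal form must be supplemented by a third law, which comes from the radiation of angular momentum and selects a rotation rate. In particular, for every $N\ge5$ and every charge $0<|k|<N/4$, there is a vortex necklace of $N$ peaks that spirals into the singularity. It turns against its own circulation, at a rate proportional to $G^{1+2q}|\log G|^{3q/2}$, where $G$ is the blowup rate and $q=\tan(\pi/2N)$. These solutions are discretely self-similar but not self-similar.

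## I. Introduction

The focusing nonlinear Schrödinger (NLS) equation models intense light beams, attractive Bose–Einstein condensates and plasma waves [1,2]. When the nonlinearity is strong enough relative to the dimension, its solutions can collapse in finite time. In the plane, with nonlinearity $|\psi|^{2\sigma}\psi$, the threshold is $\sigma=1$. Beyond it one expects self-similar collapse, with a blowup rate $G$ that tends to zero as $\sigma\downarrow1$.

For a single peak this picture has a rigorous basis. Merle, Raphaël and Szeftel [3] proved stable collapse at the self-similar rate near the threshold. Bahri, Martel and Raphaël [4] constructed the exact profile and its exponentially small bifurcation law, and Li [5] developed a stability theory for it. Further from the threshold, profiles with one or several humps have been certified with computer assistance [6,7]. All of these profiles are radial.

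Experiments suggest a richer family. A vortex in an attractive planar condensate breaks into a necklace of Townes-like peaks [8]. Motivated by this, Chapman, Kavousanakis, Charalampidis, Kevrekidis and Kevrekidis [9] extended their one-dimensional study [10] and computed many planar multi-peaked profiles. By matched asymptotics they obtained a force balance for the peak positions, a normal form linking $\sigma$ to $G$, and the leading eigenvalues. Their derivation is formal, and all their peaks share one phase. They single out vortical states, the ones relevant to the experiment, as a direction for future work.

Here we treat arbitrary phases and give complete proofs. Vortical states require a wider ansatz. A collapsing profile leaks mass through a potential barrier, and the mass balance gives the normal form. It also leaks angular momentum, and this second balance needs a second free parameter, an angular velocity $\Omega$. Both leaks are exponentially small, but $\Omega$ is fixed by their ratio and can be of algebraic size. We know of no earlier construction of NLS blowup with a rotating profile.

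Several ingredients come from other work.

- The rotated self-similar ansatz is attributed to G. Perelman in the Navier–Stokes literature [11].
- Rings of solitons with a staircase phase were studied by Desyatnikov and Kivshar [12] in saturable media, where there is no collapse.
- At $\sigma=1$, Martel and Raphaël [13] constructed in-phase polygons of bubbles with a different blowup law, and Simpson and Zwiers [14] treated collapsing vortex rings.
- The propagator used below is due to Carles [15], and the continuation of its resolvent between dual Lebesgue spaces appears in [5]. The use of $L^{2\sigma+2}$ for self-similar solutions goes back to [16].
- Our near-field analysis is a Lyapunov–Schmidt reduction [17] with Agmon weights [18].

Section II formulates the problem and states the results. Section III treats the near field, and Sec. IV derives the normal form and the rotation rate. Examples follow in Sec. V and open questions in Sec. VI. Appendix A contains two regularity arguments.

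## II. Theoretical Formulation and Principal Findings

We consider
$$i\psi_t+\Delta\psi+|\psi|^{2\sigma}\psi=0,\qquad x\in\mathbb R^2,\quad \sigma>1. \tag{1}$$
Let $R_\alpha$ be the rotation by $\alpha$, and let $\mathbf e(\alpha)=(\cos\alpha,\sin\alpha)$. For $G>0$ and $\Omega\in\mathbb R$ we seek
$$\psi=\lambda^{-1/\sigma}e^{i\tau}\,v\big(R_{-\Omega\tau}\,x/\lambda\big),\qquad \lambda=\sqrt{2G(T-t)}=e^{-G\tau}. \tag{2}$$
Write $\xi$ for the argument of $v$, $\vartheta$ for its polar angle, and $L=-i\partial_\vartheta$. Then (1) becomes
$$\Delta v-v+iG(\xi\cdot\nabla v+v/\sigma)+\Omega Lv+|v|^{2\sigma}v=0 . \tag{3}$$
A *finite-energy profile* is a nonzero $C^2$ solution with $\nabla v\in L^2$ and $v\in L^{2\sigma+2}$. It gives $\|\nabla\psi\|_2=\lambda^{-1/\sigma}\|\nabla v\|_2\to\infty$ as $t\to T$.

Put $v=e^{-iG|\xi|^2/4}V$, $s=1-1/\sigma$ and $\mathcal N(V)=|V|^{2\sigma}V$. Equation (3) now reads
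$$\mathcal LV=\mathcal N(V),\qquad \mathcal L=1-\Delta-P,\qquad P=\tfrac14G^2|\xi|^2+\Omega L-iGs. \tag{4}$$

Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$, and let $b_0=\int Q^2$. We use two classical facts [13,19]. First, $Q$ and its derivatives are $O(e^{-|\xi|})$, and
$$Q(\xi)\sim A|\xi|^{-1/2}e^{-|\xi|},\qquad A>0. \tag{5}$$
Second, the kernels in $H^1$ of $1-\Delta-3Q^2$ and $1-\Delta-Q^2$ are spanned by $\partial_1Q,\partial_2Q$ and by $Q$, respectively.

Comparing (5) with $Q=(2\pi)^{-1}K_0*Q^3$ at infinity gives
$$\int Q^3e^{\xi\cdot\mathbf e(\alpha)}\,d\xi=2\sqrt{2\pi}\,A . \tag{6}$$
By analyticity this also holds for small $|\mathrm{Im}\,\alpha|$. Define $J(r)=\int Q^3(\xi)\,Q(\xi+r\mathbf e(0))\,d\xi$. Moving derivatives onto $Q^3$, and using (5), (6) and dominated convergence, we find
$$(-1)^nJ^{(n)}(r)\sim2\sqrt{2\pi}\,A^2r^{-1/2}e^{-r}\qquad(r\to\infty,\ n\ge0). \tag{7}$$

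A configuration $z=(X_j,\gamma_j)_{j=1}^N\in\mathbb R^{3N}$ lists the positions and phases of the peaks. Its energy is
$$E_G(z)=\frac{b_0G^2}{8}\sum_j|X_j|^2+\sum_{i<j}\cos(\gamma_i-\gamma_j)\,J(|X_i-X_j|). \tag{8}$$
For equal phases, and with $J'$ replaced by its leading term, $\nabla E_G=0$ is the force balance of [9, Eq. (5)].

The energy is invariant under a common phase shift and under rigid rotation. Let $t_1,t_2\in\mathbb R^{3N}$ generate these motions at a configuration $z^0$, and let $\mathcal T$ be their span.

We may also impose a discrete symmetry. Take a finite group, possibly trivial, of rotations combined with constant phase shifts, which permutes the pairs $(X_j^0,e^{i\gamma_j^0})$. Let $\mathcal S\supset\mathcal T$ be the space of displacements that preserve this symmetry. Let $\Pi$ be the orthogonal projection onto $\mathcal Y=\mathcal S\cap\mathcal T^\perp$.

Set $\ell=\log(1/G_0)$. We call $z^0$ a *$B$-admissible equilibrium at $G_0$* if $\nabla E_{G_0}(z^0)=0$ and
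$$X:=\max_j|X_j^0|\le B\ell,\qquad D:=\min_{i\ne j}|X^0_i-X^0_j|\ge2\ell-B\log\ell,\qquad \|H^{-1}\|\le G_0^{-2}\ell^B, \tag{9}$$
where $H=\Pi\nabla^2E_{G_0}(z^0)|_{\mathcal Y}$. Its radiation pattern and overlap are
$$S(\alpha)=\sum_je^{i\gamma^0_j}e^{X_j^0\cdot\mathbf e(\alpha)},\qquad \varepsilon=\max_{i\ne j}e^{|X^0_i+X^0_j|-2X}. \tag{10}$$
All integrals over $\alpha$ run from $0$ to $2\pi$.

**Theorem 1.** *Fix $N\ge2$ and $B\ge2$, and put $\delta=1/(8B)$. Let $G_0$ be sufficiently small, and let $z^0$ be a $B$-admissible equilibrium at $G_0$. Define $\sigma>1$ by*
$$s=\frac{\sigma-1}{\sigma}=\frac{A^2e^{-\pi/G_0}}{Nb_0G_0}\int|S|^2d\alpha . \tag{11}$$
*Then there are $G$, $\Omega$, a configuration $z$ and a finite-energy profile $v$ such that*
$$\Big|\frac\pi G-\frac\pi{G_0}\Big|\le G_0^\delta,\qquad|z-z^0|\le G_0^{2\delta},\qquad\Big\|V-\sum_je^{i\gamma_j}Q(\cdot-X_j)\Big\|_{2\sigma+2}\le G_0 . \tag{12}$$
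*The profile has the imposed symmetry, and its angular velocity satisfies*
$$\Big|\frac\Omega G-\omega_*\Big|\le G_0^\delta\varepsilon+G_0^{2/3},\qquad \omega_*=-\frac{\mathrm{Im}\int\bar S S'\,d\alpha}{\pi\int|S'|^2d\alpha}. \tag{13}$$

For equal phases, (11) is the normal form of [9, Eq. (26)] and $\omega_*=0$. The next result needs no nondegeneracy assumption.

**Theorem 2.** *Fix integers $N\ge5$ and $0<|k|<N/4$. Put $\kappa=2\pi k/N$ and $q=\tan(\pi/2N)$. For every $\sigma>1$ close enough to $1$ there is a finite-energy profile with peaks at $X\mathbf e(2\pi j/N)$ and phases $j\kappa$. Its winding number on the circle $|\xi|=X$ is $k$. As $\sigma\downarrow1$ we have $G\to0$ and, with $D=2X\sin(\pi/N)$,*
$$b_0G^2X\sim16\sqrt{2\pi}\,A^2\cos\kappa\,\sin(\pi/N)\,D^{-1/2}e^{-D}, \tag{14}$$
$$\sigma-1\sim\frac{\sqrt\pi A^2}{b_0G\sqrt X}\,e^{2X-\pi/G}, \tag{15}$$
$$\Omega\sim-\frac{4\sin\kappa\,\sin(\pi/N)}{\pi\sqrt{\cos(\pi/N)}}\left(\frac{b_0\,|\log G|^{3/2}}{16\sqrt\pi A^2\cos\kappa\,\sin^2(\pi/N)}\right)^{q}G^{1+2q}. \tag{16}$$

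In particular $\Omega\ne0$, so the peaks follow the logarithmic spirals $e^{-G\tau}R_{\Omega\tau}X_j$. Up to a constant phase, $\psi$ is invariant under the NLS scaling about $(0,T)$ with ratio $e^{2\pi G/(N|\Omega|)}$. It is not invariant under all ratios, because $|v|$ is not radial.

## III. Analysis of the Near Field

### A. Parameters and norms

Fix $z^0$, $G_0$ and $\sigma$ as in Theorem 1. Write $z=z^0+y$ with $y\in\mathcal Y$, $\pi/G=\pi/G_0-g$ and $\Omega=G\omega$. The unknown parameters range over the convex set
$$|y|\le G_0^{2\delta},\qquad|g|\le G_0^\delta,\qquad|\omega-\omega_*|\le G_0^\delta\varepsilon+G_0^{2/3}. \tag{17}$$
The symbol $\tilde O(b)$ denotes a quantity bounded by $C\ell^Cb$, uniformly on (17), with $C=C(N,B)$. For example, $e^{-D}=\tilde O(G^2)$. Since $G=G_0+O(G_0^2)$, we need not distinguish $G$ from $G_0$ in error terms.

The parallelogram law gives $|X^0_i+X^0_j|\le2X-D^2/(4X)$ for $i\neq j$, so $\varepsilon\le G_0^{4\delta}$. Expand $\int|S|^2$, $\int|S'|^2$ and $\mathrm{Im}\int\bar SS'$ as double sums. The terms with $i\ne j$ are $\tilde O(\varepsilon e^{2X})$. The terms with $i=j$ total at least $2e^{2X}/\ell$ in the first two integrals, and they vanish in the third. Hence $\omega_*=\tilde O(\varepsilon)$, and
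$$\int|S|^2,\ \int|S'|^2\ge\frac{e^{2X}}{\ell},\qquad |\omega|\le G^{3\delta},\qquad s\le e^{-3/G},\qquad\eta:=G|\omega|+G^{6/5}\le2G^{1+3\delta}. \tag{18}$$

Let $p=2\sigma+2$, with conjugate exponent $p'$, and let $\langle f,h\rangle=\int f\bar h$. Put
$$r_j=|\xi-X_j^0|,\qquad r=\min_jr_j,\qquad d_j=\min(r_j,1/G_0),\qquad d=\min_jd_j,$$
$$\|u\|_*=\|e^{2d/3}u\|_p,\qquad\|f\|_{**}=\|e^{7d/4}f\|_{p'} .$$
The norms $\|\cdot\|_{*j}$ and $\|\cdot\|_{**j}$ use $d_j$ in place of $d$. Hölder's inequality gives
$$\|wu\|_{**}\le\|e^{13d/12}w\|_{p/(2\sigma)}\|u\|_* . \tag{19}$$
Since $\frac23(2\sigma+1)>\frac74$, it also bounds the $**$ norm of any product of total degree $2\sigma+1$ by the corresponding product of $*$ norms.

### B. The outgoing resolvent

Let $\mathcal K=\mathcal L-iGs$, and write $\tilde f=e^{-iG|\xi|^2/4}f$. Differentiation shows that the unitary group $U(t)=e^{-it\mathcal K}$ is given by
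$$\widetilde{U(t)f}\,(\xi)=e^{-(i+G)t}\big[e^{i\theta(t)\Delta}\tilde f\,\big]\big(e^{-Gt}R_{\Omega t}\xi\big),\qquad\theta(t)=\frac{1-e^{-2Gt}}{2G}. \tag{20}$$
It commutes with rotations. The free dispersive estimate gives, for $n=0,1,2$,
$$\|U(t)\|_{p'\to p}\le\Big(\frac{G}{4\pi\sinh G|t|}\Big)^{1-2/p},\qquad\int_0^\infty t^ne^{Gst}\|U(t)\|_{p'\to p}\,dt\le CG^{-n-1/2}. \tag{21}$$
We can therefore define
$$\mathcal R=i\int_0^\infty e^{Gst}U(t)\,dt:\ L^{p'}\to L^p,\qquad \mathcal R_0=(1-\Delta)^{-1}. \tag{22}$$
Integrating $\frac d{dt}\big(e^{Gst}U(t)f\big)$ gives $\mathcal{LR}f=\mathcal{RL}f=f$ for Schwartz functions. By approximation, $\mathcal{LR}f=f$ for all $f\in L^{p'}$. Likewise $\mathcal{RL}w=w$ for compactly supported $w\in H^1$ with $\mathcal Lw\in L^{p'}$. By dominated convergence, $\mathcal R$ is strongly continuous in $(G,\Omega)$.

**Lemma 1.** *We have $\|\mathcal R_0f\|_*\le C\|f\|_{**}$ and $\|(\mathcal R-\mathcal R_0)f\|_*\le\tilde O(\eta)\|f\|_{**}$. The same holds for the norms with index $j$.*

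*Proof.* The weight $d$ is 1-Lipschitz, and $e^{2|\xi|/3}K_0(|\xi|)$ lies in every $L^m$ with $1\le m<\infty$. By Young's inequality, $\|\mathcal R_0f\|_*$ is bounded by $C\|e^{2d/3}f\|_{p'}$ and also by $C\|e^{2d/3}f\|_2$. This proves the first claim.

Let $\mathcal D$ be the disc $|\xi|<1.2/G$. For $w\in H_0^1(\mathcal D)$ and $w_1=e^{3d/4}w$, integration by parts gives
$$\mathrm{Re}\langle\mathcal Lw,e^{3d/2}w\rangle\ge\|\nabla w_1\|_2^2+\big(1-\tfrac9{25}-\tfrac9{16}\big)\|w_1\|_2^2-1.2|\omega|\,\|\nabla w_1\|_2\|w_1\|_2\ge C^{-1}\|w_1\|_{H^1}^2 .$$
The same bound holds without the weight. By Lax–Milgram, $\mathcal Lw=f$ has a solution $w\in H_0^1(\mathcal D)$. Sobolev's inequality then gives $\|e^{3d/4}w\|_{H^1}\le C\|f\|_{**}$.

Take a radial cutoff $\chi$, supported in $\mathcal D$, equal to $1$ for $|\xi|\le1.1/G$, and with uniformly bounded derivatives. Then
$$\mathcal L(\chi w)=f-h,\qquad h=(1-\chi)f+2\nabla\chi\cdot\nabla w+w\Delta\chi .$$
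On the support of $h$ we have $d=1/G_0$, so $\|h\|_{p'}\le CG^{-1}e^{-3/(4G)}\|f\|_{**}$. From $\chi w=\mathcal R(f-h)=\mathcal R_0(f-h+P\chi w)$ we obtain
$$(\mathcal R-\mathcal R_0)f=(\mathcal R-\mathcal R_0)h+\mathcal R_0P\chi w .$$
The first term is exponentially small in the $*$ norm, by (21) and because $\frac34>\frac23$. On $\mathcal D$ we have $|\xi|\le C(\ell+d)$, so the spare factor $e^{-d/12}$ absorbs the coefficients of $P$. Thus $\|e^{2d/3}P\chi w\|_2\le\tilde O(G^2+|\Omega|)\|f\|_{**}$. The proof for $d_j$ is identical. ∎

### C. The correction near each peak

Let $\mathcal N_1(u)=|u|^2u$, and let primes on $\mathcal N,\mathcal N_1$ denote real-linear derivatives. Put
$$Q_j=e^{i\gamma_j}Q(\cdot-X_j),\qquad W=\sum_jQ_j,\qquad F_0=\sum_j\mathcal N_1(Q_j)=(1-\Delta)W .$$
Let $Z_{ja}$, for $a=1,2,3$, be the derivatives of $Q_j$ in its three parameters $z_{ja}$. Set $Y_{ja}=(1-\Delta)Z_{ja}/\|Z_{ja}\|_{H^1}^2$. Then
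$$(1-\Delta)Z_{ja}=\mathcal N_1'(Q_j)Z_{ja},\qquad Y_{ja}=O(e^{-3r_j}),\qquad \mathrm{Re}\langle Y_{ja},Z_{jb}\rangle=\delta_{ab}.$$

Let $\mathbf 1_j$ be the indicator of the cell $\{r=r_j\}$. We solve for functions $u_j$ and multipliers $c\in\mathbb R^{3N}$ such that
$$Q_j+u_j=\mathcal Rf_j,\qquad f_j=\mathbf 1_j\,\mathcal N(V)+\sum_ac_{ja}Y_{ja},\qquad\mathrm{Re}\langle u_j,Y_{ja}\rangle=0, \tag{23}$$
where $V=W+u$ and $u=\sum_ju_j$. Summing over $j$ gives
$$V=\mathcal RF,\qquad F=\mathcal N(V)+\sum_{j,a} c_{ja}Y_{ja}.$$
Thus $V$ solves (4) once $c=0$.

**Lemma 2.** *System (23) has a unique solution with $\sum_j\|u_j\|_{*j}+|c|\le G_0$. It is continuous on the set (17), it has the imposed symmetry, and $c\in\mathcal S$. Moreover,*
$$\sum_j\|u_j\|_{*j}+|c|+\|F-F_0\|_{**}=\tilde O(\eta), \tag{24}$$
$$\|Lu\|_*+\|L(F-F_0)\|_{**}=\tilde O(\eta). \tag{25}$$

*Proof.* Put $M_j=\mathbf 1_j\mathcal N(V)-\mathcal N_1(Q_j)-\mathcal N_1'(Q_j)u_j$. The first equation of (23) becomes
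$$u_j-\mathcal R_0\mathcal N_1'(Q_j)u_j-\sum_ac_{ja}\mathcal R_0Y_{ja}=\mathcal R_0M_j+(\mathcal R-\mathcal R_0)f_j . \tag{26}$$

*The linear part.* On $H^1$, the operator $I-\mathcal R_0\mathcal N_1'(Q_j)$ is self-adjoint and Fredholm. Its kernel is spanned by the $Z_{ja}$, which are multiples of the $\mathcal R_0Y_{ja}$. Replace the right side of (26) by a given function $h$. Then $u_j-h$ solves the same equation with right side $\mathcal R_0\mathcal N_1'(Q_j)h\in H^1$.

Under the orthogonality conditions there is therefore a unique solution, and $\|u_j\|_p+|c_j|\le C\|h\|_p$. Also $\|\mathcal N_1'(Q_j)u_j\|_{**j}\le C\|u_j\|_p$. The equation and Lemma 1 now give $\|u_j\|_{*j}+|c_j|\le C\|h\|_{*j}$.

*The error when all $u_i$ vanish.* For bounded $w$ we have $|\mathcal N(w)-\mathcal N_1(w)|\le Cs|w|^{2.9}$, and the derivatives differ by at most $Cs|w|^{1.9}$. In the $j$th cell, $r_i\ge\max(r_j,D-r_j)$ for $i\ne j$, and
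$$|M_j|\le Cse^{-2.9r_j}+Ce^{-2r_j}\sum_{i\ne j}e^{-r_i}.$$
Outside this cell, $r_j\ge D/2$ and $|M_j|\le Ce^{-3r_j}$. After multiplication by $e^{7r_j/4}$, the bounds not involving $s$ are largest at $r_j=D/2$. Hence $\|M_j\|_{**j}=\tilde O(e^{-5D/8})=\tilde O(G^{5/4})$.

*The Lipschitz constant.* The variation of $M_j$ under increments $\dot u_i$, with sum $\dot u$, is
$$\mathbf 1_j[\mathcal N'(V)-\mathcal N'(W)]\dot u+\mathbf 1_j[\mathcal N'(W)-\mathcal N_1'(Q_j)]\dot u+\mathbf 1_j\mathcal N_1'(Q_j)\sum_{i\ne j}\dot u_i-(1-\mathbf 1_j)\mathcal N_1'(Q_j)\dot u_j .$$
We bound each term in the $**j$ norm by a multiple of $\sum_i\|\dot u_i\|_{*i}$, using $d_i\ge\max(d_j,D/2)$ in the cell.

- For the first term the multiple is $O(G)$, by Hölder's inequality.
- In the second, the coefficient is $O(se^{-1.9r_j}+e^{-3r_j/2-D/4})$, and (19) applies.
- The third gains a factor $e^{-D/3}$ from the weight of $\dot u_i$.
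- In the fourth, the coefficient is $O(e^{-2r_j})$ with $r_j\ge D/2$, and (19) applies.

So $M_j$ has Lipschitz constant $o(1)$ on the ball of radius $G_0$. On that ball, $f_j$ is bounded and Lipschitz in the $**j$ norm. By Lemma 1, (26) defines a contraction, and its fixed point has size $\tilde O(\eta)$. The identity $f_j-\mathcal N_1(Q_j)=M_j+\mathcal N_1'(Q_j)u_j+\sum_ac_{ja}Y_{ja}$ completes (24).

The norms and cells do not depend on $(y,g,\omega)$, so continuity follows from the uniform contraction principle. The system commutes with the imposed group, so uniqueness gives the symmetry and $c\in\mathcal S$. Estimate (25) is proved in Appendix A. ∎

### D. Solvability conditions

**Lemma 3.** *We have $c=-\nabla E_G(z)+\tilde O(\eta^2)$.*

*Proof.* Pairing $\mathcal L(Q_j+u_j)=f_j$ with $Z_{ja}$ gives
$$c_{ja}=-\mathrm{Re}\langle P(Q_j+u_j),Z_{ja}\rangle-\mathrm{Re}\langle M_j,Z_{ja}\rangle . \tag{27}$$
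Moving $P$ onto $Z_{ja}$ shows that $Pu_j$ contributes $\tilde O(\eta^2)$. Since $\langle LQ_j,Q_j\rangle=0$ for all parameter values,
$$\mathrm{Re}\langle PQ_j,Z_{ja}\rangle=\partial_{z_{ja}}\big(b_0G^2|X_j|^2/8\big)+O(s).$$
The main part of $M_j$ is $\mathcal N_1'(Q_j)\sum_{i\ne j}Q_i$. Its pairing with $Z_{ja}$ is
$$\partial_{z_{ja}}\sum_{i\ne j}\mathrm{Re}\langle Q_i,\mathcal N_1(Q_j)\rangle=\partial_{z_{ja}}\sum_{i\ne j}\cos(\gamma_i-\gamma_j)J(|X_i-X_j|).$$

It remains to integrate the rest of $M_j$ against $|Z_{ja}|\le Ce^{-r_j}$. Put $w=V-Q_j$. Inside the cell, apart from terms that contribute $O(s)$, the rest is bounded by
$$C\Big(e^{-r_j}|w|^2+|w|^{2\sigma+1}+e^{-2r_j}\sum_{i\ne j}|u_i|\Big).$$
As $r_i+r_j\ge D$, this contributes $\tilde O(\eta^2+e^{-3D/2}+\eta e^{-2D/3})$. Outside the cell, the integrand carries a factor $e^{-3r_j}$ with $r_j\ge D/2$, and contributes $\tilde O(e^{-3D/2})$. All these terms are $\tilde O(\eta^2)$, because $\eta\ge G^{6/5}$. ∎

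## IV. Normal Form and Rotation Rate

The gradient of $E_G$ has no component along the phase and rotation directions. The corresponding two conditions are decided by exponentially small terms.

### A. Far field

Let $S_z$ be the pattern (10) evaluated at $z$, with Fourier coefficients $S_m$. Define
$$\Theta(\mu)=\int|S_z(\alpha-i\mu/2)|^2d\alpha=2\pi\sum_m|S_m|^2e^{m\mu}.$$

**Lemma 4.** *For $n=0,1$,*
$$\frac12\int_{\mathbb R}\langle U(t)F,L^nF\rangle\,dt=A^2e^{-\pi/G}\big[\Theta^{(n)}(\pi\omega)+\tilde O(Ge^{2X})\big]. \tag{28}$$

*Proof. Step 1: factorization.* For a Schwartz function $f$, put
$$f^\sharp(\mathbf k)=e^{-i|\mathbf k|^2/(2G)}\int\tilde f e^{-i\mathbf k\cdot\xi}d\xi,\qquad\mathcal A[f](\alpha)=\int_0^\infty\rho^{-i/G}f^\sharp\big(\rho\,\mathbf e(\alpha+\omega\log\rho)\big)\,d\rho .$$
By (20), $(U(t)f)^\sharp(\mathbf k)=e^{(G-i)t}f^\sharp(e^{Gt}R_{\Omega t}\mathbf k)$. Apply Plancherel's theorem, write $\mathbf k=\rho\,\mathbf e(\alpha+\omega\log\rho)$, and replace $t$ by the variable $\rho'=e^{Gt}\rho$. The result is
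$$\int_{\mathbb R}\langle U(t)f,h\rangle\,dt=\frac1{4\pi^2G}\int\mathcal A[f]\,\overline{\mathcal A[h]}\,d\alpha . \tag{29}$$
By (21), $\mathcal A$ extends to $L^{p'}$ with $\|\mathcal A[f]\|_{L^2(d\alpha)}\le C\|f\|_{p'}$, and (29) still holds.

*Step 2: contour deformation.* Take $f\in C_c^\infty$ and set $\log\rho=\zeta-i\pi/2$. Move the line $\mathrm{Im}\,\zeta=\pi/2$ to the contour
$$\zeta=\nu+i\beta(\nu),\qquad\beta(\nu)=\max\big(-\tfrac12,\min(\nu,\tfrac12)\big),\qquad\nu\in\mathbb R .$$
Nothing is lost as $\nu\to-\infty$, because $d\rho=-ie^\zeta d\zeta$. As $\nu\to+\infty$, let $b=\pi/2-\mathrm{Im}\,\zeta\in[0,(\pi-1)/2]$. The Gaussian factor is at most $\exp(-be^{2\nu}/(CG))$. By the Paley–Wiener theorem, the Fourier transform is at most $C_me^{-m\nu}\exp(C_fbe^\nu)$ for every $m$. So nothing is lost there either.

We obtain $\mathcal A[f]=\int\tilde f\,\Psi\,d\xi$, where
$$\Psi(\xi,\alpha)=-ie^{(i-\pi)/(2G)}\int\exp\Big(\frac{i\varphi(\zeta)}G+\zeta-e^\zeta\,\xi\cdot\mathbf e\big(\alpha+\omega\zeta-\tfrac{i\pi\omega}2\big)\Big)d\zeta \tag{30}$$
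and $\varphi(\zeta)=\frac12(e^{2\zeta}-1)-\zeta=\zeta^2+\frac23\zeta^3+\cdots$. By density, this formula holds for all compactly supported $f\in L^{p'}$.

*Step 3: the kernel.* On the contour, $\mathrm{Im}\,\varphi=\frac12e^{2\nu}\sin2\beta-\beta$. The inequalities $x-x^3/6\le\sin x\le x$ for $x\ge0$, together with the convexity of the exponential, give
$$\mathrm{Im}\,\varphi\ge\nu^2\ \ (|\nu|\le\tfrac12),\qquad\mathrm{Im}\,\varphi\ge\tfrac14\ \ (\nu\le-\tfrac12),\qquad\mathrm{Im}\,\varphi\ge0.2\,e^{2\nu}\ \ (\nu\ge\tfrac12).$$
The last term in the exponent of (30) has modulus at most $e^{\nu+3|\omega|}|\xi|$. Here $e^{\nu+3|\omega|}\le1.7$ for $\nu\le\frac12$, and $e^{\nu+3|\omega|}\le1.7+0.15e^{2\nu}$ for all $\nu$. Therefore
$$|\Psi|\le CG^{1/2}e^{-\pi/(2G)}e^{1.7|\xi|}\qquad(|\xi|\le1/G). \tag{31}$$

Now let $|\xi|\le\ell^2$. By the same bounds, the range $|\nu|\ge G^{1/2}\ell^2$ contributes less than any power of $G$ to the integral. On the remaining range, $\zeta=(1+i)\nu$ and
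$$e^{i\varphi/G}=e^{-2\nu^2/G}\big(1+\tfrac{2i}{3G}\zeta^3+\tilde O(G)\big).$$
The other factor of the integrand and its first two derivatives are $\tilde O(e^{|\xi|})$. Expand that factor to first order in $\zeta$. The odd terms integrate to zero, so
$$\Psi=\Gamma\big[e^{-\xi\cdot\mathbf e(\alpha-i\pi\omega/2)}+\tilde O(Ge^{|\xi|})\big],\qquad|\Gamma|^2=\pi Ge^{-\pi/G}, \tag{32}$$
where $\Gamma$ does not depend on $\xi$ or $\alpha$.

*Step 4: the amplitude.* Let $\|f\|_{**}=\tilde O(1)$, and split $f$ into three parts.

- The part in $|\xi|\ge1/G$ has $L^{p'}$ norm at most $e^{-7/(4G)+C\ell}$. Since $\frac74>\frac\pi2$, Step 1 shows that its amplitude is exponentially small relative to $\Gamma$.
- By (31), the part in $\ell^2\le|\xi|\le1/G$ contributes at most $|\Gamma|e^{-\ell^2/25+C\ell}$.
- For $|\xi|\le\ell^2$ we use (32), together with $\tilde f=(1+\tilde O(G))f$ and $\int_{|\xi|\le\ell^2}|f|e^{|\xi|}\le Ce^X\|f\|_{**}$.

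Apply this to $f=L^nF$. By (24) and (25), we may replace $F$ by $F_0$ in the leading term. The integral of $F_0$ is evaluated by (6), and integration by parts turns $L$ into $-i\partial_\alpha$. Thus, in $L^2(d\alpha)$,
$$\mathcal A[L^nF]=2\sqrt{2\pi}A\,\Gamma\big[(-i\partial_\alpha)^nS_z(\alpha+\pi-i\pi\omega/2)+\tilde O(Ge^X)\big].$$
Substituting in (29) gives (28). ∎

Formula (28) shows that rotation multiplies the tunnelling rate of the $m$th angular harmonic by $e^{\pi m\omega}$. This is how $\omega$ can cancel the radiated angular momentum.

### B. Balances of mass and angular momentum

Define
$$\mathcal B_0=-\mathrm{Re}\Big\langle\sum c_{ja}Y_{ja},\,iV\Big\rangle,\qquad\mathcal B_1=-\mathrm{Re}\Big\langle\sum c_{ja}Y_{ja},\,\partial_\vartheta V\Big\rangle . \tag{33}$$
Both are continuous on (17), since $\partial_\vartheta$ can be moved onto $Y_{ja}$.

**Lemma 5.** *We have*
$$\mathcal B_0=A^2e^{-\pi/G}\big[\Theta(\pi\omega)+\tilde O(Ge^{2X})\big]-Gs\big[Nb_0+\tilde O(G^{-1/2}\eta)\big], \tag{34}$$
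$$\mathcal B_1=A^2e^{-\pi/G}\big[\Theta'(\pi\omega)+\tilde O(Ge^{2X})\big]+Gs\,\tilde O(G^{-1/2}\eta). \tag{35}$$

*Proof.* Clearly $\mathrm{Re}\langle\mathcal N(V),iV\rangle=0$. By (25) we have $\partial_\vartheta V\in L^p$, so $\mathrm{Re}\langle\mathcal N(V),\partial_\vartheta V\rangle=p^{-1}\int\partial_\vartheta|V|^p=0$. We may therefore replace the sums in (33) by $F$. This gives
$$\mathcal B_n=\mathrm{Im}\langle\mathcal RF,L^nF\rangle=\mathrm{Re}\int_0^\infty e^{Gst}h_n(t)\,dt,\qquad h_n(t)=\langle U(t)F,L^nF\rangle .$$
Since $h_n(-t)=\overline{h_n(t)}$, expanding in $s$ and using (21) yields
$$\mathcal B_n=\frac12\int_{\mathbb R}h_n\,dt+Gs\,\mathrm{Re}\int_0^\infty t\,h_n\,dt+\tilde O(s^2G^{-1/2}).$$
The first term is given by (28).

For the second term, write $F=\mathcal KW+F_1$. By (24) and (25), $\|F_1\|_{p'}+\|LF_1\|_{p'}=\tilde O(\eta)$. Each factor $\mathcal K$ acts on $U(t)$ as $i\,d/dt$. Two integrations by parts therefore give
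$$\int_0^\infty t\,\langle U(t)\mathcal KW,\mathcal KL^nW\rangle\,dt=-\langle W,L^nW\rangle .$$
One integration by parts and (21) bound each cross term by $\tilde O(G^{-1/2}\eta)$. The term quadratic in $F_1$ is $\tilde O(G^{-3/2}\eta^2)$, which is smaller. Finally, $\langle W,W\rangle=Nb_0+\tilde O(G^2)$ and $\langle W,LW\rangle=\tilde O(G^2)$. ∎

### C. Proof of Theorem 1

We first solve $\Pi c=0$, $\mathcal B_0=0$ and $\mathcal B_1=0$.

By (7), the third derivatives of $E_G$ near $z^0$ are $\tilde O(G^2)$. Also $\nabla E_G-\nabla E_{G_0}=\tilde O(G^3)$. Lemma 3, (9) and (18) give
$$-H^{-1}\Pi c=y+\tilde O(|y|^2+G+G^{6\delta})=y+\tilde O(G^{4\delta}). \tag{36}$$

Next, $\Theta(\pi\omega)=\big(1+\tilde O(|y|+|\omega|)\big)\int|S|^2$. From (11) and (34),
$$\frac{\mathcal B_0}{Nb_0G_0s}=e^g-1+\tilde O(G^{2\delta})=g+\tilde O(G^{2\delta}). \tag{37}$$

Finally, $\Theta'(0)=\mathrm{Im}\int\bar S_zS_z'$ contains only terms with $i\ne j$. It therefore differs from its value at $z^0$ by $\tilde O(|y|\varepsilon e^{2X})$. Moreover, $\Theta''(0)=\int|S'|^2+\tilde O(|y|e^{2X})$, and $\Theta'''=\tilde O(e^{2X})$ between $0$ and $\pi\omega$. By (11), $Gs\,e^{\pi/G}=\tilde O(e^{2X})$. Hence (35) gives
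$$\frac{e^{\pi/G}\mathcal B_1}{\pi A^2\int|S'|^2}=\omega-\omega_*+\tilde O\big(|y|(\varepsilon+|\omega|)+\omega^2+G^{1/2}|\omega|+G^{7/10}\big). \tag{38}$$
As $\omega=\tilde O(\varepsilon+G^{2/3})$, this error is $o(G^\delta\varepsilon+G^{2/3})$.

In each of (36)–(38), the error is smaller than the corresponding radius in (17). Subtracting the three left sides from $(y,g,\omega)$ thus defines a continuous map of the set (17) into itself. By Brouwer's theorem there is a point where $\Pi c=0$ and $\mathcal B_0=\mathcal B_1=0$.

At that point $c\in\mathcal T$, because $c\in\mathcal S$. The functions $iW$ and $-\partial_\vartheta W$ are the derivatives of $W$ under a common phase shift and under rigid rotation of $z$. Inserting this in (33), and using (24) and (25), we get
$$0=\mathcal B_0=-c\cdot t_1+o(|c|),\qquad0=\mathcal B_1=c\cdot t_2+o(|c|).$$
The vectors $t_1,t_2$ are orthogonal and have length at least $1$. Hence $c=0$, and $V=\mathcal R\mathcal N(V)$ solves (4).

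Elliptic regularity gives $V\in C^2$, and Appendix A gives $\nabla v\in L^2$. The estimates (12) and (13) follow from (17) and (24). ∎

## V. Examples

### A. Vortex necklaces: proof of Theorem 2

Take $X_j^0=X\mathbf e(2\pi j/N)$ and $\gamma_j^0=j\kappa$, and impose the symmetry $V(R_{2\pi/N}\xi)=e^{i\kappa}V(\xi)$. Then $\mathcal Y$ is the one-dimensional space of radial displacements. By symmetry, $\nabla E_G$ lies in $\mathcal Y$. So an equilibrium is a zero of
$$\frac1N\frac{dE_G}{dX}=\frac{b_0G^2X}4+\sum_{j=1}^{N-1}\cos(j\kappa)\,\sin\frac{\pi j}N\;J'\Big(2X\sin\frac{\pi j}N\Big).$$

For large $X$, the terms $j=1$ and $j=N-1$ dominate both the sum and its derivative. Since $\cos\kappa>0$, (7) shows that the sum is negative and increasing for $X\ge X_*$, where $X_*$ does not depend on $G$. For small $G$ there is therefore exactly one zero $X(G)>X_*$. It is continuous in $G$ and satisfies (14).

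Consequently $D=2\ell-\frac32\log\ell+O(1)$ and $H\ge b_0G_0^2/4$. The equilibrium is thus $B$-admissible for some $B=B(N,k)$. The right side of (11) is positive and continuous in $G_0$, and it tends to $0$ with $G_0$. Theorem 1 therefore applies for every $\sigma$ close enough to $1$.

The diagonal terms give, in terms of modified Bessel functions,
$$\int|S|^2\sim2\pi NI_0(2X),\qquad\int|S'|^2\sim\pi NXI_1(2X).$$
Since $I_m(x)\sim e^x/\sqrt{2\pi x}$, the first relation gives (15). For any configuration,
$$\mathrm{Im}\int\bar SS'=2\pi\sum_{i\ne j}\sin(\gamma^0_j-\gamma^0_i)\,\det(X_i^0,X_j^0)\,\frac{I_1(|X^0_i+X^0_j|)}{|X^0_i+X^0_j|}.$$
For the necklace, the $2N$ ordered pairs of neighbours dominate. They have $|X^0_i+X^0_j|=2X\cos(\pi/N)$, so $\varepsilon=e^{-qD}$ and
$$\omega_*\sim-\frac4\pi\sin\kappa\,\sin\frac\pi N\;\frac{I_1(2X\cos(\pi/N))}{I_1(2X)}\sim-\frac{4\sin\kappa\,\sin(\pi/N)}{\pi\sqrt{\cos(\pi/N)}}\,e^{-qD}.$$

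Now $2q\le2\tan(\pi/10)<0.65<\frac23$. Hence $G^{2/3}=o(\varepsilon)$, and (13) gives $\Omega\sim G\omega_*$. Eliminating $e^{-D}$ by (14) yields (16). By (12), all these relations are unchanged when $(G_0,z^0)$ is replaced by $(G,z)$.

It remains to compute the winding number. Consider the arc of $|\xi|=X$ between the peaks with phases $0$ and $\kappa$. There $r\le D/(2\cos(\pi/2N))+1\le0.53D+1$. The moduli of these two peaks add up to at least $C^{-1}\ell^{-1/2}e^{-r}$, while the other peaks contribute $O(e^{-D})$.

Interior $W^{2,p'}$ estimates for $\mathcal Lu=F-F_0+PW$, together with (24), give $|u|\le\tilde O(\eta)e^{-2r/3}$ on the arc. This is negligible, because $\eta e^{r/3}=O(G^{0.6})$. Hence $\mathrm{Re}(e^{-i\kappa/2}V)>0$ on the arc.

Along the arc, the argument of $V$ therefore changes by less than $\pi$ in modulus. By symmetry the change is $\kappa$ modulo $2\pi$, so it equals $\kappa$. The $N$ arcs together give $2\pi k$. ∎

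### B. In-phase states

Suppose that $z^0$ is also invariant under a reflection. Then $\omega_*=0$. Add the reflection to the group and fix $\omega=0$, so that $\mathcal R$ commutes with it. Now $t_2\perp\mathcal S$, and (36) and (37) alone give $c=0$. Theorem 1 then holds with $\Omega=0$ exactly.

This covers every in-phase regular polygon, including the two-peak state, by the convexity argument above. It also covers polygons with at most six vertices and an extra peak at the centre. In that case $\mathcal Y$ contains one more direction, the relative phase of the centre, and $H$ is diagonal. The extra entry is a negative multiple of $J(X)$, which is of order $G^2\ell$ because $X=D$. These cases include the configurations (i)–(vi) of [9, Fig. 5].

## VI. Conclusions and Future Challenges

Near the cubic threshold, multi-peaked collapse is governed by three laws. The force balance $\nabla E_G=0$ fixes the positions and relative phases. The mass balance (11) fixes the blowup rate. The angular momentum balance (13) fixes the rotation. The first two extend the formal predictions of [9] to arbitrary phases and are proved here for admissible equilibria. The third holds automatically for mirror-symmetric states, and it makes vortex necklaces spiral.

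Several questions remain open. We have not studied the spectrum, and in view of [9] we expect the necklaces to be unstable. The profiles have finite energy but, like the single-peaked one, are not expected to have finite mass. Obtaining $H^1$ solutions with the same asymptotics would require extending [5] to profiles that rotate and vanish at a point. It would also be interesting to follow the branches to moderate $G$ and to find out whether they join a radial vortex ring.

## Appendix A: Two Regularity Arguments

### 1. Proof of (25)

For $0<|h|\le\ell^{-2}$, write $f^h=f\circ R_h$ and $\delta_hf=(f^h-f)/h$. Such rotations change $d$ by at most $1$. Both resolvents commute with $\delta_h$, and $u=\mathcal R(F-F_0)+(\mathcal R-\mathcal R_0)F_0$. Lemma 1 therefore gives
$$\|\delta_hu\|_*\le C\|\delta_h(F-F_0)\|_{**}+\tilde O(\eta). \tag{A1}$$
Decompose
$$F-F_0=[\mathcal N(W+u)-\mathcal N(W)]+[\mathcal N(W)-F_0]+\sum c_{ja}Y_{ja}.$$
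In the $j$th cell, the gradient of the second bracket obeys the pointwise bound found for $M_j$ in Lemma 2. Since $|\xi|\le X+r$, the last two terms contribute $\tilde O(\eta)$ to $\|\delta_h(F-F_0)\|_{**}$.

Put $m=|W|+|W^h|+|u|+|u^h|$. The difference quotient of the first bracket is at most
$$Cm^{2\sigma}|\delta_hu|+Cm^{2\sigma-1}(|u|+|u^h|)\,|\delta_hW| .$$
The second product has $**$ norm $\tilde O(\eta)$, by Hölder's inequality. For any fixed $\varrho>0$, (19) bounds the norm of the first product by
$$\big(o(1)+Ce^{-\varrho/2}\big)\|\delta_hu\|_*+C_\varrho\|\delta_hu\|_{L^{p'}(r\le\varrho)} .$$
The last norm is at most $C\ell\,\|\nabla u\|_{L^{p'}(r\le\varrho+1)}$. This is $\tilde O(\eta)$, by (24) and the interior estimate for $\mathcal Lu=F-F_0+PW$.

Fix $\varrho$ so large that the term containing $\|\delta_hu\|_*$ can be absorbed in (A1). Then $\|\delta_hu\|_*+\|\delta_h(F-F_0)\|_{**}=\tilde O(\eta)$, uniformly in $h$. Letting $h\to0$ gives (25). ∎

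### 2. Finiteness of the energy

Here $G$ is fixed, and constants may depend on it. Let $\tilde U(t)$ be the group acting on $\tilde f$ in (20). Then
$$v=i\int_0^\infty e^{Gst}\,\tilde U(t)\,\mathcal N(v)\,dt .$$
By (20), translating $\tilde U(t)f$ by $\mathbf h$ amounts to translating $f$ by $e^{-Gt}R_{\Omega t}\mathbf h$, which is a shorter vector. Put $m(\epsilon)=\sup_{|\mathbf h|\le\epsilon}\|v(\cdot+\mathbf h)-v\|_p$. Since $v\in C^1$, (21) and Hölder's inequality give, for $\epsilon\le1$ and any $\varrho>0$,
$$m(\epsilon)\le C_\varrho\,\epsilon+C\|v\|^{2\sigma}_{L^p(|\xi|>\varrho)}\,m(\epsilon).$$
Taking $\varrho$ large gives $m(\epsilon)\le C\epsilon$. Thus $\nabla v\in L^p$, and so $\nabla\mathcal N(v)\in L^{p'}$.

Differentiating (20) now gives
$$\nabla v=i\int_0^\infty e^{G(s-1)t}R_{-\Omega t}\,\tilde U(t)\nabla\mathcal N(v)\,dt,$$
where the rotation acts on the vector index. We expand the square of the $L^2$ norm and use unitarity, first for Schwartz functions and then by density. By (21), and because $s<1$,
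$$\|\nabla v\|_2^2\le C\|\nabla\mathcal N(v)\|_{p'}^2\int_0^\infty\!\!\int_0^\infty e^{G(s-1)(t+t')}\|U(t-t')\|_{p'\to p}\,dt\,dt'<\infty .\qquad∎$$
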